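\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}
\usepackage[top=1.3in,bottom=1.3in,left=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\tB}{\widetilde{\mathbf B}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\geo}{\mathrm{geo}}
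\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{Finiteness of geometrically irreducible local systems in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth variety over a number field, or over any finitely generated field of characteristic zero. We show that $Y$ carries only finitely many geometrically irreducible $\Qlb$-local systems of rank $r$ up to twist, and that their number is bounded independently of $\ell$. No condition is imposed on coefficient fields, weights or ramification. This follows from a local theorem. On a variety with good reduction over a $p$-adic field of ramification index $e$, every geometrically irreducible local system of rank $r<(p-1)/e$ has a twist that is unramified if $\ell\neq p$ and crystalline if $\ell=p$. The proof uses $p$-adic differential equations in families and the finiteness theorems of Lafforgue and Abe.
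\end{abstract}
\maketitle

\section{Introduction}

Our local results concern the following situation.

\begin{setup}\label{setup}
Let $K$ be a finite extension of $\Q_p$ with residue field $k$ and absolute ramification index $e$. Let $X/\cO_K$ be smooth and projective with geometrically connected fibers, let $S\subset X$ be a relative simple normal crossings divisor, and put $U=X\setminus S$. Fix a positive integer $r$ and a prime $\ell$, which may equal $p$.
\end{setup}

All representations are continuous, and we omit base points. A $p$-adic local system on $U_K$ is called \emph{crystalline} if it is crystalline on the generic fiber of the $p$-adic completion of $U$.

\begin{thm}\label{local}
In the situation of Setup \ref{setup}, assume that $er<p-1$.
\begin{enumerate}
\item Let $\rho\colon\pi_1(U_K)\to\GL_r(\Qlb)$ be geometrically irreducible. Then there is a character $\chi\colon G_K\to\Qlb^\times$ such that $\rho\otimes\chi$ factors through $\pi_1(U)$ if $\ell\neq p$, and is crystalline if $\ell=p$.
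\item There are only finitely many such $\rho$ up to twisting by characters of $G_K$. Their number is bounded independently of $\ell$.
\end{enumerate}
\end{thm}

Since part (2) has no hypothesis on $\rho$ at $p$, it can be applied to a global local system at a prime chosen in advance. For a field $F$, let $F^{(d)}\subset\bar F$ be the compositum of all extensions of $F$ of degree at most $d$.

\begin{thm}\label{global}
Let $F$ be a finitely generated field of characteristic zero, let $Y/F$ be a smooth geometrically connected variety, and let $r,d\geq1$. There is a constant $B=B(Y,r,d)$ such that for every prime $\ell$ the set
\[
\left\{\rho\colon\pi_1(Y_{F^{(d)}})\to\GL_r(\Qlb)\ \middle|\ \rho|_{\pi_1(Y_{\bar F})}\text{ is irreducible}\right\}\Big/\text{ isomorphism on }\pi_1(Y_{\bar F})
\]
has at most $B$ elements.
\end{thm}

By Schur's lemma, two such representations are geometrically isomorphic exactly when they differ by a Galois character. Thus Theorem \ref{global} is the characteristic zero counterpart of the finiteness theorem of Lafforgue and Deligne over finite fields \cite{Laf,EK}. Its prototype in rank one is the theorem of Katz and Lang \cite{KaLa}. Deligne's finiteness theorem for variations of Hodge structure \cite{Del} and Litt's for arithmetic local systems \cite{Lit} both fix the coefficient field. We let the coefficient field vary and restrict the field of definition instead. Torsion characters show that one of the two restrictions is needed.

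As an example, let $A$ be an abelian scheme over $Y$, of any dimension, on which a number field $E$ acts up to isogeny. Suppose $F\subset\mathbb C$, and suppose that the Betti $H^1$ is an absolutely irreducible $E$-local system of rank $r$. Distinct embeddings of its trace field give distinct elements of the set above. So the trace field has degree at most $B(Y,r,1)$.

The starting point of this paper is the theorem of Krishnamoorthy, Yang and Zuo \cite{KYZ}. They prove finiteness for log crystalline $\Z_{p^f}$-local systems when $K$ is unramified and the Hodge--Tate weights lie in an interval of length $p-1$. Liu and Yang \cite{LY} removed the conditions on $K$ and the weights, for any fixed coefficient field. Those results hold in every rank, but crystallinity is a hypothesis in them. In Theorem \ref{local} it is a conclusion. In its range, Theorem \ref{local} also strengthens the theorem of Petrov \cite{Pet}, which we use, that geometrically irreducible $p$-adic local systems are de Rham up to a twist. See Diao and Yao \cite{DY} for other rigidity properties of crystallinity. A similar inequality appears in the good reduction criteria of Raynaud \cite{Ray} and Obus \cite{Obu} for three-point covers with cyclic Sylow $p$-subgroup.

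\begin{rmk}
Theorem \ref{local}(1) fails for $er=p-1$. Take $K=\Q_p$ and $U=\mathbb P^1\setminus\{0,1,\infty\}$. A suitable multiple of $t^{p-1}(1-t)$ defines a cover of $U_K$ with monodromy group $S_p$. The standard representation has rank $p-1$, and its projective local monodromy at $\infty$ has order $p$. If a twist were unramified or crystalline, the associated finite projective representation would extend to $U$ by purity. This contradicts Abhyankar's lemma.
\end{rmk}

\section{Preliminaries}

We begin by reducing the two finiteness statements to curves.

\begin{lem}\label{curves}
It is enough to prove Theorem \ref{local}(2) and Theorem \ref{global} in relative dimension one.
\end{lem}

\begin{proof}
As in \cite[Lemma 2.1]{KYZ}, we cut $X$ by lifts of hypersurfaces supplied by Poonen's Bertini theorem \cite{Poo}. This gives a smooth relative curve $C\subset X$ transverse to $S$. By the Lefschetz theorem, $\pi_1((C\cap U)_{\bar K})\to\pi_1(U_{\bar K})$ is surjective. So restriction to $C$ preserves geometric irreducibility and is injective on geometric isomorphism classes. For $Y$, use a general complete intersection curve in a normal crossings compactification of an affine open subset.
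\end{proof}

In the rest of this section $X$ has arbitrary dimension and $p$ is odd. Unless we say otherwise, we replace $K$ by the completion of its maximal unramified extension. Thus $k$ is algebraically closed and $e$ is unchanged. Put $W=W(k)$ and let $\pi$ be a uniformizer of $K$. For a perfect $k$-algebra $R$ and a Banach space $Z$ over $W[1/p]$, write
\[Z_R=W(R)\,\widehat\otimes_W\,Z.\]

Let $\cK$ be the completion of the function field of $X$ at the generic point of $X_k$. Let $I\subset G_\cK$ be the inertia group and $P\subset I$ the wild inertia group. Let $I^\geo$ be the kernel of the surjection from $I$ to the inertia group of $K$. Since $\pi$ is a uniformizer of $\cK$, we have $I^\geo\subset P$.

Fix an algebraic closure $\kappa$ of $k(X)$. A \emph{lift} is an $\cO_K$-morphism $x\colon\Spec\cO_{K_\kappa}\to X$ extending the geometric generic point $\Spec\kappa\to X_k$. It embeds the completed maximal unramified extension of $\cK$ into $K_\kappa$, and so induces a homomorphism $G_{K_\kappa}\to I$. We denote pullback by $x^*$.

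\begin{lem}\label{type}
Let $V$ be a de Rham $\Q_p$-local system on $U_K$. There is a representation $\tau$ of $I$ over $W(\kappa)[1/p]$ with finite image, functorial in $V$, with the following properties.
\begin{enumerate}
\item For every lift $x$, the action of $G_{K_\kappa}$ on $D_\pst(x^*V)$ is $x^*\tau$.
\item Let $K'/K$ be a finite Galois extension such that $\tau$ is trivial on the inertia group of $\cK K'$. Then $V$ is semistable over $\cK K'$. The monodromy operator $N$ and the operators $\tau(g)$ act by horizontal endomorphisms of $D_\dR(V)\otimes\cK K'$, compatibly with every lift.
\end{enumerate}
The same holds when $k$ is finite.
\end{lem}

\begin{proof}
By Ohkubo's monodromy theorem for imperfect residue fields \cite{Ohk}, $V$ becomes semistable over a finite Galois extension $\cL/\cK$. The module $D_\st$ over $\cL$ is an $F$-isocrystal $\cD$ on the residue field of $\cL$, together with an endomorphism $N$. Taking horizontal sections in the comparison isomorphism gives a $G_\cL$-equivariant isomorphism
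\begin{equation}\label{assoc}
\cD(B_\st(C))\cong V\otimes B_\st(C),
\end{equation}
where $C$ is the completed algebraic closure of $\cK$. This isomorphism characterizes $\cD$. Hence $\Gal(\cL/\cK)$ acts semilinearly on $\cD$ so as to make \eqref{assoc} equivariant for $G_\cK$, and $I$ acts linearly. Let $\tau$ be the action of $I$ on $\cD(W(\kappa))[1/p]$. Pulling \eqref{assoc} back along $x$ gives (1).

In (2), $\cD$ descends to the residue field of $\cK K'$. For the separable part of the residue extension this is Galois descent. For the inseparable part it holds because Frobenius pullback is an equivalence on $F$-isocrystals. Then \eqref{assoc} shows that $V$ is semistable over $\cK K'$. The operators $N$ and $\tau(g)$ are endomorphisms of the isocrystal $\cD$, whose value on $\cO_{\cK K'}$ is $D_\dR(V)\otimes\cK K'$.
\end{proof}

We call $\tau$ the \emph{type} of $V$. If $V$ has finite monodromy, its type is $V|_I$ with scalars extended.

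A \emph{chart} is an affine open $\Spec A\subset X$ with \'etale coordinates $T_1,\dots,T_n$ such that $S$ is cut out by $T_1\cdots T_s$, the functions $T_1,\dots,T_s$ have a common zero on the special fiber, and the other $T_i$ are units. Charts cover $X_k$. Each chart has a \emph{Teichm\"uller lift} $x$, determined by $T_i\mapsto[T_i]$. A valuation ring $R$ of $\kappa$ is \emph{adapted} to the chart if it dominates the local ring of $A/\pi$ at a point of codimension one. Such a ring is perfect and of rank one, and $x$ maps $A$ into $W(R)\otimes_W\cO_K$.

\begin{lem}\label{extendR}
Let $V$ be a $\Z_p$-local system on $U_K$. Let $x$ be the Teichm\"uller lift of a chart and let $R$ be adapted to it. Then $x^*V$ extends to a local system on $\Spec K_R$.
\end{lem}

\begin{proof}
By Abhyankar's lemma, each $V/p^j$ extends uniquely over $A[T_1^{1/m},\dots,T_s^{1/m}][1/p]$ for $m$ sufficiently divisible. The $T_i$ have compatible systems of roots in $R$. Pull back along $T_i^{1/m}\mapsto[T_i^{1/m}]$.
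\end{proof}

Next we attach a leading coefficient to a wild character. Until the end of this section, characters have $p$-power order, and we identify $\mu_{p^\infty}$ with $\Q_p/\Z_p$.

Consider a complete discretely valued field with algebraically closed residue field $k'$, a chosen uniformizer, and unit filtration $U^\bullet$. For a character $\eta$ of its Galois group $G$, let $\sw(\eta)$ be the Swan conductor. By Serre's geometric class field theory \cite{Ser61}, for each $n\geq1$ there is an isomorphism
\[
\cl_n\colon\ \{\sw\leq n\}/\{\sw<n\}\ \xrightarrow{\ \sim\ }\ \Ext(U^n/U^{n+1},\Q_p/\Z_p)=\Ext(\mathbb G_a,\Q_p/\Z_p)\cong k'.
\]
The \emph{class} $\cl_n(\eta)$ depends only on the restriction of $\eta$ to the upper ramification group $G^n$. It is compatible with extensions and automorphisms of $k'$. Transporting $\eta$ by an automorphism that fixes $k'$ and multiplies the uniformizer by $[\alpha]$ multiplies $\cl_n(\eta)$ by $\alpha^{-n}$.

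For a finite extension $L/K$, let $L_\infty$ be the completion of $L(\mu_{p^\infty})$, let $\Gamma$ be its Galois group over $L$, and let $k((u))$ be its field of norms. Put $H=\ker(G_{L_\kappa}\to\Gamma)=G_{\kappa((u))}$. We use the classes for $L_\kappa$ and $\kappa((u))$, with uniformizers taken from $L$ and $k((u))$. A character is \emph{constant} if it is pulled back from $L$, respectively from $k((u))$. The classes of constant characters are exactly the elements of $k$.

\begin{defi}
A character of $P$ is \emph{small} if it is a product of characters, each of which has an $I$-conjugacy orbit of some size $m$ with $em<p-1$.
\end{defi}

For $w$ prime to $p$, let $I_w\subset I$ be the subgroup of index $w$ containing $P$. Characters of $I_w$ are the same as characters of $P$ fixed by $I_w$. In the next lemma, $w$ is a multiple of $(p-1)!$ and $L=K(\pi^{1/w})$. This lemma is where the bound on $e$ enters.

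\begin{lem}\label{leading}
Let $\chi$ be a small character of $I_w$ that is nontrivial on $I^\geo$. There exist an integer $b\geq1$, a constant character $c$ of $H$ and an element $a\in\kappa\setminus k$ such that, for every lift $x$,
\[\sw(c^{-1}\cdot x^*\chi|_H)=b\qquad\text{and}\qquad\cl_b(c^{-1}\cdot x^*\chi|_H)=a.\]
\end{lem}

\begin{proof}
Let $\gamma$ generate $I/I_w=\Gal(L/K)$. The group of characters of $I_w$ is the direct sum, over $d\mid w$, of the parts killed by the cyclotomic polynomials $\Phi_d(\gamma)$. The same holds for $G_L$ and $G_{L_\kappa}$, compatibly with pullback. Write $\chi=\prod\chi_d$. Since $\chi$ is small, only indices with $ed<p-1$ occur.

\emph{Step 1. If $\chi_d\neq1$, then $x^*\chi_d\neq1$, and its conductor and class are independent of $x$.} The character $\chi_d$ extends to $I_d$. This is the Galois group of a complete field $\cK_d$ with separably closed residue field and absolute ramification index $ed<p-1$. By a theorem of Miki (\cite{Mik}, see \cite[\S12]{Kur}), a cyclic extension of a field with absolute ramification index less than $p-1$ has separable residue extension. So $\chi_d$ cuts out a totally ramified extension $\cK_d'/\cK_d$, defined by an Eisenstein polynomial. Its base change along $x$ is again Eisenstein, with the same ramification groups.

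Let $n$ be the last upper break and $n'$ the last lower break. The class of the base change is the class of the extension
\[0\to\Gal(\cK'_d/\cK_d)_{n'}\to U'^{\,n'}/U'^{\,n'+1}\xrightarrow{\ \mathrm{Norm}\ }U^n/U^{n+1}\to0\]
of algebraic groups, pushed out by the character. Here the first map sends $g$ to $g(\pi')/\pi'$, for a uniformizer $\pi'$ of $\cK'_d$. The second is given by an additive polynomial over the residue field of $\cK_d$ \cite[V, \S6]{Ser79}. Neither map depends on $x$. The conclusion persists after the tame base change to $L_\kappa$.

\emph{Step 2. After dividing $\chi$ by a character of $G_L$, the conductor $n\geq1$ and the class $a'$ of $x^*\chi$ are independent of $x$, and $a'\notin k$.} The element $\gamma$ acts on classes of level $j$ by $\zeta^j$, for a primitive $w$-th root of unity $\zeta$. So if $\chi_d\neq1$ and $j=\sw(x^*\chi_d)$, then $\zeta^j$ has exact order $d$. Suppose the class of $x^*\chi_d$ lies in $k$. Choose a constant character with that class and project it to the $\Phi_d$-part. This does not change the class, so dividing by it lowers the conductor. After finitely many such steps, each $\chi_d$ is trivial or has class outside $k$. They are not all trivial, because $\chi$ is nontrivial on $I^\geo$. The nontrivial ones have distinct conductors, so the largest determines $n$ and $a'$.

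\emph{Step 3. Restriction to $H$.} Put $G=G_{L_\kappa}$. There is $v>0$ with $H^v=G^n\cap H$ and $H^{v+}=G^{n+}\cap H$ \cite[Corollaire 3.3.6]{Win}. By Step 2, the restriction of $x^*\chi$ to $H^v$ is independent of $x$, and it is trivial on $H^{v+}$. Fix $x$, and choose a constant $c$ for which the conductor $b$ of $\eta=c^{-1}\cdot x^*\chi|_H$ is minimal. Then $b\leq v$.

Since $a'$ is transcendental over $k$, there is $\sigma\in\mathrm{Aut}(\kappa/k)$ with $\sigma(a')=2a'$. The character $\xi=\sigma(x^*\chi)/x^*\chi$ has conductor $n$ and class $a'$. If $\xi$ were trivial on $G^n\cap H$, it would agree on $G^n$ with a character of $\Gamma$. Such a character is constant, so this would force $a'\in k$. Hence $\xi|_H=\sigma(\eta)/\eta$ is nontrivial on $H^v$, and $b=v$. By minimality, $a=\cl_b(\eta)$ is not in $k$. It depends only on $\eta|_{H^v}$, which is independent of $x$.
\end{proof}

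We want to show that such a leading coefficient has no poles. For this we use $(\varphi,\Gamma)$-modules over $W(R)$. In Lemmas \ref{family}, \ref{integral} and \ref{hartogs}, $L/K$ is any finite extension, $R\supset k$ is a rank one valuation ring of $\kappa$, and $V$ is a $\Z_p$-local system on $\Spec L_R$, with restriction $V_\kappa$ to $L_\kappa$.

Let $J\subset(0,1)$ be a closed interval close to $1$, with endpoints in $p^\Q$. Let $\bB^J\subset\tB^J$ be the usual imperfect and perfect period rings of $L_\infty$ \cite{Ber02}. Thus $\bB^J$ is the ring of analytic functions over $W[1/p]$ on the annulus $|u|\in J$. Frobenius carries $\tB^J$ isomorphically to $\tB^{J^{1/p}}$. The rings $\bB^J_\kappa$ and $\tB^J_\kappa$ are the corresponding rings for $L_\kappa$, and $\tB^J_R$ is the period ring of the perfectoid algebra $L_{\infty,R}$.

Let $D^J$ be the $(\varphi,\Gamma)$-module of $V_\kappa$ over $\bB^J_\kappa$, and let $\nabla$ be the derivative of the action of $\Gamma$. If $V_\kappa$ is semistable, then \cite[Th\'eor\`eme 3.6, Proposition 3.7]{Ber02} give an isomorphism
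\begin{equation}\label{berger}
D^J[1/t,\log u]\cong D_\st(V_\kappa)\otimes\bB^J_\kappa[1/t,\log u],
\end{equation}
compatible with $\varphi$, $N$ and $\Gamma$. Finally, let $\widetilde M^J$ be the module of sections of $V\otimes\tB^J$ over $L_{\infty,R}$. It is finite projective over $\tB^J_R$ with a continuous action of $\Gamma$, and $\widetilde M^J\otimes\tB^J_\kappa=D^J\otimes\tB^J_\kappa$ \cite[\S\S8.5, 9.2--9.3]{KL}.

\begin{lem}\label{family}
After replacing $J$ by $J^{1/p^n}$ for any large $n$, the modules $D^J$ and $\widetilde M^J$ have a common basis. Its $\bB^J_R$-span $M^J$ is stable under $\nabla$.
\end{lem}

\begin{proof}
We first show that $\widetilde M^J$ is free. By \cite[Theorem 8.5.3]{KL}, it comes from a finite projective module over the integral perfect Robba ring of the tilt of $L_{\infty,R}$. This ring is henselian along $p$, and its reduction is the completed perfection of $R((u))$. Finite projective modules over the latter descend to some $R((u^{1/p^n}))$. So it suffices to show that finite projective $R((u))$-modules are free.

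Let such a module be the image of an idempotent $s\times s$ matrix $\varepsilon$, and let $\Lambda$ be its intersection with $R[[u]]^s$. A vector of $R^s$ lies in $\Lambda/u\Lambda$ exactly when it lifts to some $y\in R[[u]]^s$ with $(\varepsilon-1)y\in uR[[u]]^s$. These are finitely many linear conditions on finitely many coefficients of $y$. As $R$ is a valuation ring, $\Lambda/u\Lambda$ is finitely generated and hence free. Since $\Lambda$ is $u$-adically complete, it is free too.

The ring $\tB^J$, with its subrings $\Lambda_n=\varphi^{-n}(\bB^{J^{1/p^n}})$, satisfies the Tate--Sen conditions \cite[Proposition 1.1.12]{Ber08}. So do $\tB^J_R$ and $\tB^J_\kappa$ \cite[Proposition 3.1.4]{BC}. Tate--Sen descent \cite[\S3.2]{BC} gives a basis of $\widetilde M^J$ whose $\Lambda_{n,R}$-span is stable under an open subgroup of $\Gamma$, for some $n$. A basis of $D^J$ has the same property over $\kappa$. By the uniqueness part of Tate--Sen descent \cite[Lemme 3.2.5]{BC}, the matrix relating the two bases lies in $\GL(\Lambda_{n,\kappa})$ for all large $n$. Applying $\varphi^n$ gives the common basis.

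Since $\bB^J_\kappa\cap\tB^J_R=\bB^J_R$, we have $M^J=D^J\cap\widetilde M^J$. This is closed in $D^J$ and stable under $\Gamma$, so it is stable under $\nabla$.
\end{proof}

Let $\Omega$ be a finite extension of $W[1/p]$ containing $\mu_p$ and the values of the finitely many characters in use. For $\delta\in(0,1)$ not in $p^\Q$, put $\cA=\Omega\langle u/\delta,\delta/u\rangle$. Then $\cA$ and $\cA_\kappa$ are fields, and the norm of an element is attained at a unique monomial. Put $\theta=u\,d/du$.

A character $\eta$ of $H$ defines a rank one differential module over the Robba ring. Let $\cN(\eta)$ be its base change to $\cA_\kappa$. For $\delta$ close to $1$, its intrinsic radius of convergence is $\delta^{\sw(\eta)}$, by the theorem of Matsuda, Tsuzuki and Crew \cite[\S19.4]{Ked10}. The next lemma is a form of the refined radii of Xiao \cite{Xia}.

\begin{lem}\label{operator}
Let $n\geq1$, and let $\eta_1,\dots,\eta_s$ be characters of $H$ with $\sw(\eta_i)\leq n$. For $\delta$ close enough to $1$, there are a power $q$ of $p$ and $\mu\in\Omega^\times$ such that the operator
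\[\Theta=\mu\,u^{nq}\binom{\theta}{q}\]
has the following property: $\Theta-[\cl_n(\eta_i)^q]$ is topologically nilpotent on $\cN(\eta_i)$ for each $i$.
\end{lem}

\begin{proof}
Put $\omega=p^{-1/(p-1)}$ and assume $\delta^n>\omega$. Let $q$ be the least power of $p$ with $\delta^{nq}<\omega$. Then $\beta=\omega\delta^{-nq}$ satisfies $1<\beta<p$.

Let $\sw(\eta)\leq n$. By the Frobenius antecedent theorem of Christol and Dwork \cite[Theorem 10.4.2]{Ked10}, $\cN(\eta)$ is the pullback along $v=u^q$ of a module of intrinsic radius $\delta^{q\sw(\eta)}$. Choose a generator $\mathbf e$ of that module, so that $v\,d/dv$ acts on coefficients as $Z=v\,d/dv+h(v)$. The intrinsic radius is $\omega/|h|$ if $|h|>1$, and is at least $\omega$ otherwise. Hence $|h|\leq\beta$, with equality exactly when $\sw(\eta)=n$.

The module $\cN(\eta)$ is the orthogonal sum, over $0\leq j<q$, of the spaces $\{u^jf(v)\mathbf e\}$. On the $j$-th space $\theta$ acts as $j+qZ$, and
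\[
\binom{j+qZ}{q}=(-1)^{q-1-j}\binom{q-1}{j}^{-1}Z\prod_{\substack{0\leq i<q\\ i\neq j}}\Big(1+\frac{qZ}{j-i}\Big).
\]
The numerical factor is $1$ modulo $p$, and $\|qZ/(j-i)\|\leq\beta/p<1$. Therefore $\|\binom\theta q-h\|<\beta$. Modulo elements of smaller norm, an element of norm at most $\beta$ has the form $[\tilde a](\zeta_p-1)u^{-nq}$ for a unique $\tilde a\in\kappa$. Let $\tilde a(\eta)$ be this coefficient for $h$, and put $\Theta_0=(\zeta_p-1)^{-1}u^{nq}\binom\theta q$. Then $\Theta_0-[\tilde a(\eta)]$ is topologically nilpotent. This property characterizes $\tilde a(\eta)$.

The computation used only that $|h|\leq\beta$, and $h$ is additive under tensor products. So $\tilde a$ is additive in $\eta$. It vanishes exactly when $\sw(\eta)<n$, and it lies in $k$ when $\eta$ is constant. Transport by $u\mapsto\alpha u$ corresponds to the substitution $u\mapsto[\alpha]u$ in $\cN(\eta)$, so it multiplies $\tilde a$ by $\alpha^{-nq}$.

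Fix a constant character $c_0$ with $\cl_n(c_0)=1$. If $\cl_n(\eta_i)=\alpha^{-n}$ is nonzero, then $\eta_i$ is the transport of $c_0$ times a character of conductor less than $n$. Thus $\tilde a(\eta_i)=\tilde a(c_0)\cl_n(\eta_i)^q$ in all cases. Only finitely many characters have been used, so one $\delta$ serves for all of them. Take $\Theta=[\tilde a(c_0)]^{-1}\Theta_0$.
\end{proof}

The following integrality statement is the key step. For characters, it is analogous to Kato's regularity theorem for refined Swan conductors \cite{Kat}.

\begin{lem}\label{integral}
Assume that $V_\kappa$ is de Rham and that $H$ acts on $D_\pst(V_\kappa)$ through characters $\eta_1,\dots,\eta_s$. Let $b\geq1$, and assume there are constant characters $c_i$ with $\sw(c_i^{-1}\eta_i)\leq b$ for all $i$. Then $\cl_b(c_1^{-1}\eta_1)\in R$.
\end{lem}

\begin{proof}
We may take the $\eta_i$ to be distinct. By Lemma \ref{family}, we can choose $\delta\in J$ outside $p^\Q$ and as close to $1$ as we need. Put $M=M^J\otimes\cA_R$ and $M_\kappa=M\otimes\cA_\kappa$. The element $\nabla(u)$ is nonzero in the field $\cA$, so $\theta=u\nabla(u)^{-1}\nabla$ acts on $M$.

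Apply \eqref{berger} over a Galois extension of $L_\kappa$ where $V_\kappa$ is semistable, and descend. Since $t$ is invertible in $\cA$, this gives a decomposition of differential modules $M_\kappa=\bigoplus M_i$. It corresponds to the isotypic decomposition of $D_\pst$. Filtering by the kernels of the powers of $N$ shows that $M_i$ is a successive extension of copies of $\cN(\eta_i)$. The module $\cN(c_1^{-1})$ is defined over $\cA$. Twisting by it, we may assume that $c_1=1$.

Let $n=\max(b,\sw(\eta_1),\dots,\sw(\eta_s))$. Take $\Theta$ as in Lemma \ref{operator} and put $a_i=\cl_n(\eta_i)^q$. Then $\Theta$ preserves $M$, and $\Theta-[a_i]$ is topologically nilpotent on $M_i$. Suppose $Q\in W(R)[Y]$ takes the value $0$ or $1$ at each $[a_i]$. Then $Q(\Theta)^{p^j}$ converges, as $j\to\infty$, to the projector onto the sum of the $M_i$ with $Q([a_i])=1$. This projector preserves $M$, because $M$ is closed in $M_\kappa$. So it cuts out a $\theta$-stable direct summand of $M$.

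Suppose $n>b$. Then every $a_i$ lies in $k$, and $a_1=0$. Take $Q=\prod_{a_i\neq0}(1-[a_i^{-1}]Y)$. The resulting summand involves $\eta_1$, and only characters of conductor less than $n$. Replace $M$ by this summand and repeat. Finitely many levels occur, so one choice of $\delta$ works throughout. We may therefore assume that $n=b$, with $M$ finite projective over $\cA_R$.

Suppose that some $a_i$ is not in $R$, and put
\[Q_0=\prod_{a_i\in R}(Y-[a_i]),\qquad Q_\infty=\prod_{a_i\notin R}(1-[a_i^{-1}]Y).\]
The values of $Q_\infty$ at the roots of $Q_0$ are units of $W(R)$. So there is $Q\in W(R)[Y]$ that is divisible by $Q_0$ and congruent to $1$ modulo $Q_\infty$. We obtain a summand $M'\subset M$ with $M'_\kappa=\bigoplus_{a_i\notin R}M_i\neq0$.

Let $y$ generate the ideal of $R$ spanned by the $a_i^{-1}$ with $a_i\notin R$. It is not a unit, and $Q_\infty=1-[y]Q_1$ with $Q_1\in W(R)[Y]$. The operator $Q_\infty(\Theta)$ is topologically nilpotent on $M'$. Hence $[y]Q_1(\Theta)$ is invertible on $M'$, and $M'=[y]M'$. But $\bigcap_j[y]^j\cA_R=0$, because $R$ has rank one. So $M'=0$, a contradiction. Thus $a_1\in R$, and its $q$-th root lies in $R$ as well.
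\end{proof}

The last two lemmas of this section are needed only for $\ell=p$. They extend the operators of Lemma \ref{type} across the residue discs, including those that meet $S$. They are close in spirit to Tsuji's purity theorem for crystalline local systems; see \cite{Moo}.

\begin{lem}\label{hartogs}
Assume that $V_\kappa$ is semistable. Let $\cE$ be a finite projective $L_R$-module with compatible identifications of $\cE\otimes L_\kappa$ with $D_\dR(V_\kappa)$, and of $\cE\otimes B_\dR(L_{\infty,R})$ with the sections of $V\otimes B_\dR$ over $L_{\infty,R}$. Put $D=\cE\cap D_\st(V_\kappa)$. Then
\[\cE=D\otimes_{W[1/p]}L,\qquad\varphi(D)=D,\qquad N(D)\subset D.\]
\end{lem}

\begin{proof}
Take $J$ as in Lemma \ref{family}, long enough that Berger's localization maps $\iota_m$ are defined on it for two consecutive large integers $m$. Put $L_m=L(\mu_{p^m})$. The map $\iota_m\colon\bB^J[1/t,\log u]\to L_m((t))$ is $\varphi^{-m}$-semilinear over $W$. Its $L$-linear extension is injective. Indeed, it is Taylor expansion at a point of a connected annulus over $L$, and $\log u$ is transcendental over the meromorphic functions on that annulus.

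Using \eqref{berger}, put $D'=D_\st(V_\kappa)\cap M^J[1/t,\log u]$. This is stable under $N$. On $D_\st(V_\kappa)$ we have $\iota_m=\varphi^{-m}$. We claim that
\begin{equation}\label{claim}
\cE=\varphi^{-m}(D')\otimes_{W[1/p]}L .
\end{equation}
Granting this for both values of $m$, we get $D=\varphi^{-m}(D')=\varphi^{-m-1}(D')$, and the lemma follows.

Let $(\lambda_i)$ be a basis of $L$ over $W[1/p]$, and let $(\mathbf e_j)$ be the basis of Lemma \ref{family}. Every $z\in D_\dR(V_\kappa)$ is uniquely of the form $\sum\lambda_i\iota_m(d_i)$ with $d_i\in D_\st(V_\kappa)$. Write $d_i=\sum f_{ij}\mathbf e_j$ with $f_{ij}\in\bB^J_\kappa[1/t,\log u]$. The $\iota_m(\mathbf e_j)$ form a basis of $\cE\otimes B_\dR(L_{\infty,R})$. By induction on the filtration,
\[B_\dR(L_{\infty,R})\cap L_{m,\kappa}((t))=L_{m,R}((t)).\]
It follows that $z\in\cE$ if and only if $\sum_i\lambda_i\iota_m(f_{ij})\in L_{m,R}((t))$ for all $j$.

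The $W$-module $W(\kappa)/W(R)$ is complete and torsion free. So $W(R)$ is the common kernel of the $W$-linear forms $\psi\colon W(\kappa)\to W$ that vanish on it. This set of forms is stable under conjugation by $\varphi$. Applying the forms coefficientwise, the condition on $z$ becomes $\sum_i\lambda_i\iota_m(\psi f_{ij})=0$ for all $j$ and $\psi$. By the injectivity above, this says that all $\psi f_{ij}$ vanish, that is, that all $d_i$ lie in $D'$. This proves \eqref{claim}.
\end{proof}

We recall what we need from Diao, Lan, Liu and Zhu \cite[Theorems 1.1, 3.2.7 and 3.2.12]{DLLZ}. A de Rham local system $V$ on $U_K$ has an associated algebraic connection $D_\dR(V)$ with regular singularities. There is a functorial comparison
\begin{equation}\label{comparison}
H^0(U_{\bar K},V)\otimes_{\Q_p}B_\dR\cong H^0_\dR(U_K,D_\dR(V))\otimes_KB_\dR,
\end{equation}
compatible with the comparison on fibers. For local systems with unipotent monodromy along the boundary, the logarithmic extension $D_{\dR,\log}$ has nilpotent residues and is a tensor functor. In particular it commutes with duals, so the natural map $D_{\dR,\log}(V)\otimes\cO\mathbb B_{\dR,\log}\to V\otimes\cO\mathbb B_{\dR,\log}$ is an isomorphism.

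\begin{lem}\label{charts}
Let $V$ be a de Rham $\Z_p$-local system on $U_K$ whose local monodromy eigenvalues along $S_{\bar K}$ are $m$-th roots of unity, with $p\nmid m$. Given a chart, let $A'$ be the $p$-adic completion of $A[T_1^{1/m},\dots,T_s^{1/m}]$, and let $\cE'$ be $D_{\dR,\log}$ of the pullback of $V$ to $A'[1/p]$.
\begin{enumerate}
\item In the situation of Lemma \ref{type}(2), the operators $N$ and $\tau(g)$ preserve $\cE'\otimes_KK'$.
\item Suppose instead that $k$ has $p^f$ elements and that $V$ is crystalline over $\cK$. Let $\Phi$ be the $\cO_K$-linear Frobenius lift of $A'$ that raises the coordinates to the power $p^f$. Then the Frobenius structure at the generic point extends to a horizontal isomorphism $\Phi^*\cE'\cong\cE'$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $A'$ is formally smooth with integral special fiber, and the pullback of $V$ has unipotent local monodromy. Let $x$ be the Teichm\"uller lift of $A'$, let $R$ be adapted, and put $L=K'$ and $\cE=\cE'\otimes_xL_R$.

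On the tower obtained by adjoining all roots of unity and all roots of the coordinates, $\cO\mathbb B^+_{\dR,\log}$ is a power series ring over $\mathbb B_\dR^+$ in the variables $\log(T_i/[T_i^\flat])$ \cite[\S2.3]{DLLZ}. Set these variables equal to zero in the comparison isomorphism, and pull back to $L_{\infty,R}$ using the Teichm\"uller roots of Lemma \ref{extendR}. This shows that $\cE$ satisfies the hypotheses of Lemma \ref{hartogs}.

By that lemma, $N$ preserves $\cE$. The group $\Gal(K'/K)$ acts semilinearly on $\cE$, and on $D_\st(V_\kappa)$ this action is $\tau$. So $\tau(g)$ preserves $D$, and its $K'$-linear extension preserves $\cE$. In case (2), we have $\cE=D\otimes_{W(k)}\cO_K$, and $\varphi^f\otimes1$ is a bijection of this module. The lift $x$ intertwines $\Phi$ with $\varphi^f\otimes1$. So the Frobenius structure and its inverse are defined over $L_R$.

Embed the projective modules involved as summands of free modules. It remains to show that an element of the completed fraction field of $A'$ (tensored with $K'$) lies in $A'[1/p]\otimes K'$ if its image lies in $L_R$ for every adapted $R$. Write $A'=A'_0\otimes_{W(k)}\cO_K$ with $A'_0$ \'etale over the $W(k)$-algebra of the coordinates. Taking coordinates in a basis of $K'$, we reduce to an element $z$ of the completed local ring of $A_0'$ at $(p)$ whose image lies in every $W(R)$. Then $z\bmod p$ is regular in codimension one, so it lies in $A'_0/p$. Subtract a lift, divide by $p$, and repeat.
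\end{proof}

\section{The Proof}

The argument is summarized by the diagram below, in which $X$ and $Y$ are curves and $K$ is again finite over $\Q_p$.
\[
\xymatrix@C=2.4cm@R=1cm{
\mathrm{Good}(K)\ar@{->>}[r]^-{\text{Theorem \ref{local}(1)}}\ar[d]_{\text{special fiber}}&\mathrm{Geo}(K)&\mathrm{Geo}(F^{(d)})\ar@{_(->}[l]_-{F^{(d)}\subset K}\\
\mathrm{Coef}(k)
}
\]
The terms have the following meaning.
\begin{itemize}
\item $\mathrm{Geo}(K)$ is the set of geometric isomorphism classes of geometrically irreducible rank $r$ representations of $\pi_1(U_K)$. The set $\mathrm{Geo}(F^{(d)})$ is the one in Theorem \ref{global}.
\item $\mathrm{Good}(K)$ consists of the geometrically irreducible rank $r$ representations of $\pi_1(U_K)$ that factor through $\pi_1(U)$ if $\ell\neq p$, or are crystalline if $\ell=p$.
\item $\mathrm{Coef}(k)$ is the set of irreducible tame objects of rank $r$ on $U_k$, up to twisting by rank one objects on $\Spec k$. The objects are $\Qlb$-local systems if $\ell\neq p$, and overconvergent $F$-isocrystals with $\overline\Q_p$-coefficients if $\ell=p$.
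\end{itemize}
For $\ell\neq p$, the set $\mathrm{Coef}(k)$ is finite, of cardinality independent of $\ell$, by the Langlands correspondence \cite{Laf,EK}. For $\ell=p$ it is finite by \cite{Abe} and \cite[Corollary 4.3]{AE}. We will show that the left horizontal arrow is surjective and factors through the image of the vertical one.

One more lemma is needed. It uses the properness of $X$, which may have any dimension.

\begin{lem}\label{constant}
Let $V$ be a de Rham $\Z_p$-local system on $U_K$ with type $\tau$. If $\tau|_P$ is a sum of small characters after extending scalars, then $\tau(I^\geo)=1$.
\end{lem}

\begin{proof}
We may assume that $k$ is algebraically closed. Choose a multiple $w$ of $(p-1)!$, prime to $p$, with $\tau(I_w)=\tau(P)$, and put $L=K(\pi^{1/w})$. Then $\tau|_{I_w}$ is a sum of small characters $\chi_i$. Those that are trivial on $I^\geo$ come from $G_L$. Suppose there are others. To each of them Lemma \ref{leading} attaches a triple $(b_i,c_i,a_i)$ that is valid for all lifts. Number them so that $b_1$ is maximal.

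The variety $X_k$ is normal and proper, and $a_1\notin k$. So the minimal polynomial of $a_1$ over $k(X)$ has a coefficient with a pole at some point $z$ of codimension one. Hence there is a valuation ring $R$ of $\kappa$ that dominates $\cO_{X_k,z}$ and does not contain $a_1$. Choose a chart containing $z$, with Teichm\"uller lift $x$.

By Lemma \ref{extendR}, $x^*V$ extends over $L_R$. By Lemma \ref{type}(1), $H$ acts on its $D_\pst$ through the characters $x^*\chi_i|_H$. Lemma \ref{integral}, applied with $b=b_1$, gives $a_1\in R$. This is a contradiction.
\end{proof}

We will use the following observation twice. Consider an $r$-dimensional representation of $I$ with finite image, over an algebraically closed field of characteristic different from $p$, where $er<p-1$. Irreducible representations of a finite $p$-group have $p$-power dimension, and $r<p$. So the restriction to $P$ is a sum of characters. The group $I$ permutes these, with orbits of size at most $r$. Hence every character of the image of $P$ is small.

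\begin{proof}[Proof of Theorem \ref{local}(1) for $\ell\neq p$]
Let $\bar\rho$ be the reduction of $\rho$ with respect to a stable lattice, and let $G$ be its image. Let $V=\Z_p[G]$ be the local system given by the regular representation. It has finite monodromy, so it is de Rham with type $V|_I$. By the observation above, Lemma \ref{constant} applies to $V$. Thus $\bar\rho(I^\geo)=1$. The group $\rho(I^\geo)$ is then both pro-$p$ and pro-$\ell$, so it is trivial.

Let $\breve K$ be the completed maximal unramified extension of $K$. Each finite quotient of $\rho$ becomes unramified at the generic point of the special fiber over some finite extension $K'/\breve K$. By Zariski--Nagata purity it then extends to $U_{\cO_{K'}}$. For every such $K'$, the group $\pi_1(U_{\cO_{K'}})$ is the tame fundamental group of $U_{\bar k}$ \cite[Appendix A]{LO}, and $\pi_1(U_{\bar K})$ surjects onto it. So $\rho$ kills the kernel of this specialization map. In other words, $\rho$ factors through the surjection
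\[\pi_1(U_K)\twoheadrightarrow\pi_1(U)\times_{G_k}G_K.\]
The inertia group $I_K$ is a normal subgroup of the target, and it commutes with the image of $\pi_1(U_{\bar K})$. By Schur's lemma it acts by a character, which is invariant under $G_K$. Since $G_K=I_K\rtimes\widehat\Z$, this character extends to $G_K$. Twisting by the inverse of an extension finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(1) for $\ell=p$]
Petrov's theorem \cite{Pet} says that a geometrically irreducible $\overline\Q_p$-local system on a smooth variety over $K$ is de Rham after twisting by a character of $G_K$. So we may assume that $\rho$ is de Rham. Realize it over a finite extension $E/\Q_p$, and let $V$ be the underlying $\Z_p$-local system of a lattice.

Each component of $S_{\bar K}$ is defined over a finite unramified extension $K''$ of $K$. The set of eigenvalues of the local monodromy along it is stable under raising to the powers given by the cyclotomic character of $G_{K''}$. So these eigenvalues are roots of unity. One of order divisible by $p$ would have at least $(p-1)/e>r$ conjugates. Hence their orders are prime to $p$, and Lemma \ref{charts} applies to $V$.

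The type $\tau$ commutes with $E$. After extending scalars, it is therefore a sum of $r$-dimensional representations. By the observation above and Lemma \ref{constant}, $\tau$ factors through $\Gal(K'/\breve K)$ for a finite Galois extension $K'/\breve K$.

By Lemma \ref{charts}(1), the operators $N$ and $\tau(g)$ extend over the Kummer cover of every chart. The extensions are determined by their values at the generic point. So they descend and glue to analytic horizontal endomorphisms of $D_\dR(V)$ on $U_{K'}$ that are meromorphic along $S$. By GAGA they are algebraic. They commute with $E$.

Apply \eqref{comparison} to the local system of $E$-linear endomorphisms. Since $\rho$ is geometrically irreducible, the algebra of $E$-linear horizontal endomorphisms is $E\otimes_{\Q_p}K'$. This algebra is reduced, so $N=0$. Each $\tau(g)$ preserves $D_\st$ and commutes with $\varphi$, so it lies in $E^\times$.

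Thus $\tau$ is a finite order character $I_K\to E^\times$. By transport of structure it is invariant under $G_K$, so it extends to a finite order character of $G_K$. After twisting by the inverse of that character, the type is trivial and $N=0$. By Lemma \ref{type}(2), the twist is crystalline over $\cK$. Finally, a local system on a small formally smooth affine is crystalline if it is crystalline over the completed fraction field at the generic point of the special fiber; this is the purity theorem of Tsuji and Moon \cite[Theorem 1.1]{Moo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(2)]
By Lemma \ref{curves} we may assume that $X$ is a curve. By part (1), we need only consider $\rho\in\mathrm{Good}(K)$.

If $\ell\neq p$, then $\rho$ is a representation of $\pi_1(U)$, which is the tame fundamental group of $U_k$. It defines an element of $\mathrm{Coef}(k)$, and this element determines $\rho|_{\pi_1(U_{\bar K})}$.

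Let $\ell=p$, and identify $\overline\Q_p$ with $\bar K\subset B_\dR$. A crystalline $\rho$ is de Rham, for instance by the rigidity theorem of Liu and Zhu \cite{LZ}. Let $\cE$ be the rank $r$ component of $D_\dR(\rho)$ on which the two actions of $K$ agree. By Lemma \ref{charts}(2), on the Kummer cover of each chart $\cE$ extends to a logarithmic $F$-isocrystal with nilpotent residues. So $\cE$ defines a tame overconvergent $F$-isocrystal $\cE^\dagger$ on $U_k$.

Restriction from logarithmic isocrystals with nilpotent residues to overconvergent isocrystals is fully faithful \cite[Theorem 6.4.5]{Ked07}. Hence a horizontal section of $\cE^\dagger$ is meromorphic along $S$, and so it is an algebraic horizontal section of $\cE$. The same holds for tensor constructions in one or several such objects.

We check that $\cE^\dagger$ is irreducible, using the determinant argument of Liu and Yang \cite{LY}. Let $\cF\subset\cE^\dagger$ be a subobject of rank $s$ with $0<s<r$. A rank one object is a constant twist of one of finite order \cite[Lemma 6.1]{Abe}. So for some $j\geq1$, the line $(\det\cF)^{\otimes j}\subset(\bigwedge^s\cE^\dagger)^{\otimes j}$ is spanned by a horizontal section. Let $y$ be a point of $U_K$ specializing into $U_k$. By \eqref{comparison}, the value of this section at $y$ corresponds to a vector of $(\bigwedge^s\rho)^{\otimes j}\otimes_{\overline\Q_p}B_\dR$ fixed by $\pi_1(U_{\bar K})$. This vector determines the subspace $\cF_y\otimes B_\dR$ of $\rho\otimes_{\overline\Q_p}B_\dR$. That subspace is therefore stable under $\pi_1(U_{\bar K})$, which contradicts geometric irreducibility.

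So $\cE^\dagger$ defines an element of $\mathrm{Coef}(k)$. If $\rho_1$ and $\rho_2$ give the same element, then $\cE_1^\dagger$ and $\cE_2^\dagger$ are isomorphic as isocrystals. Hence $\cE_1\cong\cE_2$ as algebraic connections. By \eqref{comparison} there is a nonzero $\pi_1(U_{\bar K})$-equivariant map $\rho_1\to\rho_2$, and it is an isomorphism by irreducibility.

In both cases $\#\mathrm{Geo}(K)\leq\#\mathrm{Coef}(k)$, and the right side is bounded independently of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By Lemma \ref{curves} we may assume that $Y$ is a curve. Its smooth compactification and its boundary spread out to a smooth projective curve and a finite \'etale divisor over a finitely generated subring $\mathcal R\subset F$. By Cassels' embedding theorem \cite{Cas}, for infinitely many primes $p$ there is an embedding $F\hookrightarrow\Q_p$ sending $\mathcal R$ into $\Z_p$. Fix one with $p>d!\,r+1$.

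The field $K=\Q_p^{(d)}$ is finite over $\Q_p$. Since $p>d$, it is a compositum of tame extensions, so its ramification index $e$ divides $d!$. Thus $er<p-1$, and $Y_K$ is the generic fiber of some $U$ as in Setup \ref{setup}.

Extend the embedding to $\bar F\hookrightarrow\bar K$. It sends $F^{(d)}$ into $K$, and it induces an isomorphism $\pi_1(Y_{\bar K})\cong\pi_1(Y_{\bar F})$. So restriction gives an injection $\mathrm{Geo}(F^{(d)})\hookrightarrow\mathrm{Geo}(K)$. The field $K$ does not depend on $\ell$, and Theorem \ref{local}(2) provides the constant $B$.
\end{proof}

\end{document}
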